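# Percolation beyond the $L^2$ threshold in acylindrically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a Cayley graph of an acylindrically hyperbolic group. Bernoulli bond percolation on $\Gamma$ is known to have infinitely many infinite clusters between $p_c$ and the $L^2$ threshold $p_{2\to2}$. We prove that this phase extends strictly beyond $p_{2\to2}$ under a tightness condition. We obtain this conclusion unconditionally for every Cayley graph of a non-elementary word hyperbolic group, and for infinitely many Cayley graphs of every finitely generated acylindrically hyperbolic group. These results, and the inequality $p_c<p_{2\to2}$, are proved for site percolation as well.

**MSC classes:** 20F67, 60K35, 82B43

## 1. Introduction

Negative curvature forces efficient paths with nearby endpoints to travel together. This is most visible in word hyperbolic groups. It survives in a weaker form in acylindrically hyperbolic groups, which include non-elementary relatively hyperbolic groups, most mapping class groups and $\mathrm{Out}(F_n)$ for $n\ge2$ [Osi16]. For random walks on hyperbolic groups the principle is expressed by Ancona's inequalities, which S. Gouëzel extended up to the radius of convergence of the Green function [Gou14]. Past that radius the Green function is infinite. Percolation has an analogous threshold, and this paper is about crossing it.

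Let $G$ be an infinite group with a finite symmetric generating set $S$, word metric $d_S$ and Cayley graph $\Gamma$. In Bernoulli bond (or site) percolation, the edges (or vertices) of $\Gamma$ are independently open with probability $p$. Let $\tau_p(x,y)$ be the probability that an open path joins $x$ to $y$, and let $T_p$ be the matrix with these entries. We consider four thresholds:

$$\begin{aligned}
p_c&=\inf\{p:\text{there is a.s. an infinite cluster}\},\\
p_u&=\inf\{p:\text{there is a.s. exactly one infinite cluster}\},\\
p_{2\to2}&=\sup\{p:T_p\text{ is bounded on }\ell^2(G)\},\\
p_{\exp}&=\sup\{p:\tau_p(x,y)\text{ decays exponentially in }d_S(x,y)\}.
\end{aligned}$$

For $p_c<p<p_u$ there are almost surely infinitely many infinite clusters [NS81].

I. Benjamini and O. Schramm conjectured that $p_c<p_u$ on nonamenable quasi-transitive graphs [BS96]. T. Hutchcroft introduced $p_{2\to2}$ and proved the conjecture for Gromov hyperbolic graphs [Hut19]. I. Choi and D. Seo proved it for all Cayley graphs of acylindrically hyperbolic groups [CS25]. A recent preprint of OpenAI treats all nonamenable quasi-transitive graphs [OAI26]. These three results are stated for bond percolation, and each proceeds by proving

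$$p_c<p_{2\to2}\le p_u.\tag{1.1}$$

The second inequality is much less understood. Uniqueness never holds at $p_{2\to2}$ [Hut19, Section 6.2], so the inequality is strict whenever uniqueness holds at $p_u$. This covers groups with infinitely many ends and tessellations of the hyperbolic plane [BS01]. In the other direction, Hutchcroft and M. Pan proved that $p_{2\to2}=p_u$ on the product of a regular tree of degree at least three with an infinite amenable Cayley graph [HP24]. So nonamenability alone cannot improve (1.1).

We show that hyperbolicity can. A *model* for $(G,S)$ is a Gromov hyperbolic Cayley graph $X$ of $G$, for a possibly infinite generating set containing $S$, on which $G$ acts acylindrically and non-elementarily. We write $d$ for its metric. S. Balasubramanya proved that every acylindrically hyperbolic group has such a Cayley graph that is a quasi-tree [Bal17]. Adding $S$ to its generators preserves these properties. We call $T_p$ *tight* on $X$ if

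$$\lim_{m\to\infty}\big\|T_p\mathbf 1_{\{d\le D,\ d_S>m\}}\big\|=0\qquad\text{for every }D.$$

Here the indicator multiplies the matrix entrywise, and $\|\cdot\|$ is the operator norm on $\ell^2(G)$.

**Theorem 1.** *Consider bond or site percolation on any Cayley graph of a finitely generated acylindrically hyperbolic group. Then $p_c<p_{2\to2}\le p_u$. If $T_{p_{2\to2}}$ is tight on some model that is a quasi-tree or is locally finite, then*
$$p_c<p_{2\to2}<p_u.$$

For bonds, the first assertion is the theorem of Choi and Seo. We give a different proof that also covers sites, and hence yields the critical triangle condition for sites. The second assertion says that $p_{2\to2}=p_u$ can only be caused by connections between points at bounded distance in the quasi-tree.

For a word hyperbolic group we may take $X=\Gamma$, and tightness is automatic. In this case we prove more.

**Theorem 2.** *For bond or site percolation on any Cayley graph of a non-elementary word hyperbolic group,*
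$$p_c<p_{2\to2}<p_{\exp}\le p_u.$$
*Moreover, $\sum_{g\in G}\tau_p(id,g)^2=\infty$ for every $p\ge p_{2\to2}$.*

Thus these graphs have a phase with infinitely many infinite clusters and exponentially decaying connectivity, in which even the bubble diagram diverges. The weak inequality $p_{2\to2}\le p_{\exp}$ is due to Hutchcroft [Hut20].

Theorem 2 applies to infinite hyperbolic groups with property (T), which have nonuniqueness at $p_u$ [LS99]. Hutchcroft and Pan suggest that $p_{2\to2}=p_u$ may hold for many graphs with nonuniqueness at $p_u$ [HP24]. For these groups it fails for every generating set.

Finally, in every acylindrically hyperbolic group the new part of the nonuniqueness phase can be made to occupy nearly all of it.

**Theorem 3.** *Let $G$ be an acylindrically hyperbolic group with a finite symmetric generating set $S$. There are $f\in G$ and $c>0$ such that, for every $k\geq1$, bond and site percolation on $\Gamma_k=\mathrm{Cay}(G,S\cup\{f^{\pm1},\dots,f^{\pm k}\})$ satisfy*
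$$p_{2\to2}(\Gamma_k)\le k^{-c},\qquad p_u(\Gamma_k)\ge c.$$

### 1.1. A guide for the reader

Sections 2 and 3 collect the probabilistic and geometric tools. The main argument has three steps.

1. Proposition 4.1 shows that two different clusters rarely pass through the same long sequence of finite sets.
2. Proposition 5.1 shows that avoiding such sets is expensive.
3. Proposition 6.1 combines the two into a differential inequality that remains valid above $p_{2\to2}$.

Section 7 verifies the hypotheses of Proposition 6.1 and proves Theorems 1 and 2. Section 8 proves Theorem 3 by a separate counting argument. We do not use the main theorems of [Hut19], [CS25] or [OAI26].

Several ideas are borrowed. Bounding square sums over spheres at the $L^2$ threshold, and composing operators between successive barriers, are ideas from [Gou14]. Branching sets were used for percolation in [Hut19] and adapted to acylindrically hyperbolic groups in [CS25]. Cutting an operator into blocks between spheres goes back to U. Haagerup [Haa79].

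### 1.2. Discussion

We do not prove $p_{2\to2}<p_u$ for all Cayley graphs of all acylindrically hyperbolic groups. Tightness can fail, and Subsection 2.3 shows that Theorem 2 is already false for some relatively hyperbolic groups. That example has $p_u=1$, so it leaves the following open.

**Question 1.1.** Does some acylindrically hyperbolic group have a Cayley graph with $p_{2\to2}=p_u$?

The example uses an abelian subgroup of large rank, which suggests a second question.

**Question 1.2.** Does Theorem 2 hold for the fundamental groups of cusped hyperbolic $3$-manifolds?

## 2. Preliminaries I: Probability theory

### 2.1. Basic inequalities

We refer to [Gri99] for the Harris inequality, the BK inequality and Russo's formula. A *coordinate* is an edge in the bond case and a vertex in the site case. In the site case an open path must have open endpoints. We abbreviate $\tau_p(g)=\tau_p(id,g)$.

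We use four standard facts.

- The Harris inequality gives $\tau_p(gh)\ge\tau_p(g)\tau_p(h)$.
- The function $p\mapsto\tau_p(g)$ is increasing and left-continuous.
- If the infinite cluster is unique, then $\inf_g\tau_p(g)>0$ by the Harris inequality. Hence $\inf_g\tau_p(g)=0$ implies $p\le p_u$. In particular $p_{2\to2},p_{\exp}\le p_u$.
- For both bonds and sites, $\sum_g\tau_p(g)<\infty$ when $p<p_c$ [AV08].

For $p_0>0$, a *$p_0$-process* is an independent percolation in which every coordinate is open with probability at least $p_0$. It need not be invariant. We write $\tau$ and $T$ for its two-point function and matrix. The BK inequality gives

$$\mathbb P\big(\text{an open simple path from }a_0\text{ to }a_{k+1}\text{ visits }a_1,\dots,a_k\text{ in order}\big)\le p_0^{-k}\prod_{i=0}^k\tau(a_i,a_{i+1}).\tag{2.1}$$

The factor $p_0^{-k}$ accounts for the shared endpoints in the site case.

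### 2.2. Overview of the strategy

Fix $0<p_0<1$ and a finite set $\Lambda$ of coordinates. For $0\le s\le(1-p_0)/2$, let $T_{s,\Lambda}$ be the two-point matrix with parameter $p_0+s$ on $\Lambda$ and $p_0$ elsewhere. It increases entrywise to $T_{p_0+s}$ as $\Lambda$ exhausts the coordinates. Comparing densities gives

$$T_{s,\Lambda}\le T_{s+\sigma,\Lambda}\le(1+\sigma/p_0)^{\#\Lambda}\,T_{s,\Lambda}\qquad(\sigma\ge0).\tag{2.2}$$

Define the *two-arm kernel* of a process by

$$\Pi(x,y)=\sum_{u,v:\ d_S(u,v)\le2}\mathbb P(x\leftrightarrow u,\ y\leftrightarrow v,\ x\not\leftrightarrow y).$$

A closed coordinate that is pivotal for $\{x\leftrightarrow y\}$ produces such a pair $u,v$, unless it is one of the sites $x,y$. Each of those two sites is pivotal with probability at most $\tau(x,y)/p_0$. Russo's formula therefore gives the entrywise bound

$$0\le\partial_sT_{s,\Lambda}\le C_0\,(T_{s,\Lambda}+\Pi_{s,\Lambda}),\qquad C_0=C_0(p_0,S).\tag{2.3}$$

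**Lemma 2.1** (cf. [Hut19, Section 2]). *If $p_0>0$ and $T_{p_0}$ is bounded, then $p_0<p_{2\to2}$.*

*Proof.* Clearly $p_0<1$. The BK inequality gives $\Pi\le TAT$, where $A$ is the bounded matrix $\mathbf 1_{\{d_S\le2\}}$. By (2.2), the function $F(s)=\|T_{s,\Lambda}\|$ is finite and continuous. By (2.3), it satisfies $F(s)\le F(0)+C\int_0^s(F+F^2)$. Hence $F\le2F(0)$ on an interval that does not depend on $\Lambda$. Now let $\Lambda$ increase. ∎

The bound $\Pi\le TAT$ forgets that the two arms lie in different clusters. We will recover an exponential factor from this information.

### 2.3. Intuition and examples

On the $(q+1)$-regular tree, the sum of $\tau_p^2$ over a sphere of radius $j$ is of order $(qp^2)^j$. The matrix $TAT$ counts pairs of arms that leave the geodesic $[x,y]$ together and run for $j$ steps, so it diverges at $p_{2\to2}=q^{-1/2}$. Yet such arms contribute nothing to $\Pi$, because they share vertices. In a hyperbolic group the arms can avoid each other, but at a cost exponential in $j$. This leaves room to increase $p$.

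The following example shows why a hypothesis such as tightness is needed.

**Example 2.2.** Consider bond percolation on $\mathbb Z^k*(\mathbb Z/2\mathbb Z)$ with the standard generators. Let $H$ be the two-point matrix within cosets of $\mathbb Z^k$, and let $U$ swap the endpoints of every edge between cosets. Normal forms give

$$T_p=H+\sum_{n\ge1}p^n\,HU\big((H-I)U\big)^{n-1}H.$$

Let $p<p_c(\mathbb Z^k)$, so that $H$ is bounded. For large $k$ we have $b:=\sum_{a\in\mathbb Z^k\setminus\{0\}}\tau_p(a)^2<1$ by [HS90].

Split the vertices according to whether their $U$-edge points towards the base coset. Each coset contains at most one vertex of the first kind, and $U$ exchanges the two kinds. Hence $(H-I)U$ is block triangular, with diagonal blocks of norm at most $\sqrt b$. Its spectral radius is less than $1$, so $T_p$ is bounded.

For $p>p_c(\mathbb Z^k)$ there is no decay along $\mathbb Z^k$. Therefore $p_{2\to2}=p_{\exp}=p_c(\mathbb Z^k)$. At this parameter $H$ is unbounded. Since $\mathbb Z^k$ is bounded in every model [Osi16, Theorem 1.1], tightness fails.

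## 3. Preliminaries II: Hyperbolic geometry

### 3.1. Gromov hyperbolicity

Fix a model $X$. Note that $d\le d_S$. We write $|g|=d(id,g)$ and $\Sigma_n=\{g:|g|=n\}$. Closed balls for $d$ and $d_S$ are denoted by $B(o,r)$ and $B_S(o,r)$. For each ordered pair $x,y$ we fix a $d$-geodesic $z_{x,y}:\{0,\dots,d(x,y)\}\to G$ from $x$ to $y$.

Acylindricity means that for every $r$ there are $L(r)$ and $M(r)$ such that

$$|g|\ge L(r)\quad\Longrightarrow\quad\#\{k\in G:|k|\le r,\ |g^{-1}kg|\le r\}\le M(r).\tag{3.1}$$

Since the action is non-elementary, $G$ has infinitely many independent loxodromic elements [Osi16, Theorem 1.1]. In particular it has exponential growth.

Let $(x|y)_o=\frac12\big(d(o,x)+d(o,y)-d(x,y)\big)$. We fix an integer $\delta\ge1$ for which the following standard properties hold [GH90].

- **(H1)** $(x|y)_o\ge\min\{(x|w)_o,(w|y)_o\}-\delta$ for all $o,w,x,y$.
- **(H2)** Geodesics $z,z'$ from $o$ to $x$ and to $y$ satisfy $d(z(t),z'(t))\le\delta$ for $t\le(x|y)_o$.

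**Lemma 3.1.** *Let $z$ be a geodesic of length $n$ from $x$ to $y$. For all $o$ and $t$,*
$$0\le d(o,z(t))-\max\{d(o,x)-t,\ d(o,y)-(n-t)\}\le2\delta.$$
*The maximum equals $(x|y)_o+|t-(o|y)_x|$.*

*Proof.* The lower bound is the triangle inequality. Since $(x|y)_{z(t)}=0$, (H1) shows that $(x|o)_{z(t)}\le\delta$ or $(y|o)_{z(t)}\le\delta$. Either gives the upper bound. The last statement follows by expanding the products. ∎

**Lemma 3.2.** *Suppose that $y_0,\dots,y_k$ satisfy $(y_{i-1}|y_{i+1})_{y_i}\le K$ and $d(y_i,y_{i+1})>2K+3\delta$ for all $i$. Then $(y_0|y_k)_{y_i}\le K+2\delta$ for all $i$.*

*Proof.* Induction with (H1) gives $(y_0|y_{i+1})_{y_i}\le K+\delta$ and $(y_0|y_{i-1})_{y_i}>K+2\delta$. Symmetrically, $(y_k|y_{i+1})_{y_i}>K+2\delta$. Apply (H1) twice to $y_{i-1},y_0,y_k,y_{i+1}$ with base point $y_i$. ∎

From now on, $\epsilon>0$ is defined by $e^{2\epsilon\delta}=2$. The next lemma rests on the chain inequality used to construct visual metrics [GH90].

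**Lemma 3.3.** *Let $z$ be a geodesic of length $n$ from $x$ to $y$. Let $0=t_0<t_1<\dots<t_{k+1}=n$ be integers with gaps at least $10\delta$. Every simple path in $\Gamma$ from $x$ to $y$ contains disjoint subpaths $\gamma_1,\dots,\gamma_k$, in this order, such that*
$$\sum_{a\in\gamma_i}8e^{-\epsilon d(a,z(t_i))}\ge1.$$
*If $X$ is a quasi-tree, then $\gamma_i$ meets $B(z(t_i),\Delta)$ for an integer $\Delta=\Delta(X)$.*

*Proof.* The function $\pi(a)=(a|y)_x$ is $1$-Lipschitz and runs from $0$ to $n$ along the path. Let $a^\pm$ be the first vertex with $\pi\ge t_i\pm(2\delta+2)$, and let $\gamma_i$ run from $a^-$ to $a^+$. These subpaths are disjoint and correctly ordered.

Put $o=z(t_i)$. The triangle inequality gives
$$(x|a^-)_o\ge t_i-\pi(a^-)>2\delta,\qquad(y|a^+)_o\ge\pi(a^+)-t_i>2\delta.$$
Since $(x|y)_o=0$, two applications of (H1) give $(a^-|a^+)_o\le2\delta$.

Let $\varrho(a,b)=e^{-\epsilon(a|b)_o}$. We claim that every sequence $b_0,\dots,b_m$ with $m\ge1$ satisfies $\varrho(b_0,b_m)\le2\sigma$, where $\sigma=\sum_j\varrho(b_j,b_{j+1})$. Choose a step such that the sums before and after it are at most $\sigma/2$. This cuts the sequence into at most three parts. By induction, the endpoints of each part have $\varrho\le\sigma$. Then (H1) gives $\varrho(b_0,b_m)\le e^{2\epsilon\delta}\sigma=2\sigma$.

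For adjacent $a,b$ we have $\varrho(a,b)\le2e^{-\epsilon d(a,o)}$. Applying the claim to $\gamma_i$ gives
$$\tfrac12\le\varrho(a^-,a^+)\le4\sum_{a\in\gamma_i}e^{-\epsilon d(a,o)}.$$

Finally, $o$ is within $4\delta+1$ of a geodesic from $a^-$ to $a^+$, by Lemma 3.1. In a quasi-tree, a geodesic lies in a uniform neighborhood of any path with the same endpoints [Man05]. This gives $\Delta$. ∎

Balls in $X$ may be infinite. Acylindricity supplies finite substitutes.

**Lemma 3.4.** *For every $r$ there is an integer $\ell\ge10\delta$ with the following property. For every $m$ there is $\rho$ such that, whenever $d(o,o')=\ell$, the set*
$$\mathrm{Gate}_{r,m}(o,o')=\{a\in B(o,r):d_S(a,b)\le m\text{ for some }b\in B(o',r)\}$$
*has $d_S$-diameter at most $\rho$.*

*Proof.* Take $\ell\ge L(4r)+2r$. Let $a,a'$ lie in the gate, with witnesses $ag$ and $a'g'$. Then $g,g'\in B_S(id,m)$ and $|g|\ge L(4r)$. The element $k=a^{-1}a'$ satisfies
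$$|k|\le2r,\qquad|g^{-1}kg'|\le2r.$$
If $k_0$ is another solution for the same $g,g'$, then $|kk_0^{-1}|\le4r$ and $|g^{-1}kk_0^{-1}g|\le4r$. By (3.1), each of the finitely many pairs $g,g'$ admits finitely many solutions. Let $\rho$ be the largest $d_S$-length of a solution. ∎

### 3.2. A norm on kernels

All kernels on $G\times G$ will be nonnegative. For a kernel $M$, put
$$M^{(n)}=M\mathbf 1_{\{d=n\}},\qquad\|M\|_\Sigma=\sup_{k,l\ge0}\big\|M\mathbf 1_{\Sigma_k\times\Sigma_l}\big\|.$$
This norm is monotone, invariant under transposition and continuous under increasing limits. It dominates every entry of $M$, and

$$\Big(\sum_{g\in\Sigma_n}M(id,g)^2\Big)^{1/2}\le\|M^{(n)}\|_\Sigma\le\|M^{(n)}\|\le(2n+1)\|M^{(n)}\|_\Sigma.\tag{3.2}$$

The last inequality holds because only blocks with $|k-l|\le n$ are nonzero.

**Lemma 3.5.** *Fix kernels $M_0,\dots,M_k$, integers $0=t_0\le\dots\le t_{k+1}=n$ and integers $r_1,\dots,r_k\ge0$. Put $r_0=r_{k+1}=0$. For $d(x,y)=n$, let*
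$$Q(x,y)=\sum_{a_i\in B(z_{x,y}(t_i),r_i)}M_0(x,a_1)M_1(a_1,a_2)\cdots M_k(a_k,y),$$
*and let $Q$ vanish on other pairs. Then*
$$\|Q\|_\Sigma\le\prod_{i=1}^k(2r_i+2\delta+1)\ \prod_{i=0}^k\big\|M_i\mathbf 1_{\{|d-(t_{i+1}-t_i)|\le r_i+r_{i+1}\}}\big\|_\Sigma.$$

*Proof.* The indicators may be inserted by the triangle inequality. Fix $|x|$ and $|y|$. By Lemma 3.1 with $o=id$, the number $|a_i|$ lies in a set of $2r_i+2\delta+1$ integers that depends only on $|x|,|y|,n,t_i,r_i$. For each choice of the numbers $|a_i|$, the sum is bounded entrywise by a product of $k+1$ blocks. ∎

The next estimate is the main step in the proof of rapid decay for hyperbolic groups [Haa79, dlH88].

**Lemma 3.6.** *If $X$ is locally finite, then $\|T_p^{(n)}\|_\Sigma^2\le C\sum_{g\in\Sigma_n}\tau_p(g)^2$, where $C=C(X)$.*

*Proof.* Fix a nonzero block $\Sigma_k\times\Sigma_l$ and put $t=\lfloor(k+l-n)/2\rfloor$. Group its rows $x$ by $c=z_{id,x}(t)$ and its columns $y$ by $c'=z_{id,y}(t)$. By (H2), the sub-block $(c,c')$ vanishes unless $d(c,c')\le\delta$. By local finiteness, it suffices to bound the Hilbert–Schmidt norm of one sub-block.

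Suppose that $x^{-1}y=g\in\Sigma_n$ in this sub-block. Then $o=x^{-1}c$ satisfies $|o|=k-t$ and $d(o,g)\le l-t+\delta$. By Lemma 3.1, $o$ is within $3\delta+1$ of $z_{id,g}(k-t)$. So each $g$ arises from at most $\#B(id,3\delta+1)$ pairs $(x,y)$. ∎

## 4. Two-arm lemma

Call a set of vertices *full* if all coordinates of the subgraph of $\Gamma$ that it induces are open. Given sets $V_1,\dots,V_N$ and $J\subseteq\{1,\dots,N\}$, let $\tau^J(x,y)$ be the probability that an open path avoiding $\bigcup_{i\in J}V_i$ joins $x$ to $y$.

**Proposition 4.1.** *For $N\ge0$ and $0<c<1$, there are weights $w_N(J,J')\ge0$, indexed by subsets of $\{1,\dots,N\}$ and depending only on $N$ and $c$, such that*

$$\sum_{J,J'}w_N(J,J')\,2^{-8(\#J+\#J')}\le4e^{-cN/32}\tag{4.1}$$

*and the following holds. In any independent percolation on $\Gamma$, let $V_1,\dots,V_N$ be disjoint finite connected sets, each full with probability at least $c$. Then for all $x,y,u,v$,*
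$$\mathbb P(x\leftrightarrow u,\ y\leftrightarrow v,\ x\not\leftrightarrow y)\le\sum_{J,J'}w_N(J,J')\,\tau^J(x,u)\,\tau^{J'}(y,v).$$

It is essential that the constant $2^{-8}$ does not depend on $c$. To make the sets $V_i$ hard to avoid we must take them large, and then $c$ is very small.

*Proof.* Using independent auxiliary coins, choose a random set $Z$ of indices of full sets, in such a way that each index belongs to $Z$ independently with probability exactly $c$. The set $Z$ is increasing in the configuration and the coins.

Let $\mathcal C$ be the cluster of $x$, and let $U=\{i:V_i\cap\mathcal C=\emptyset\}$. If $i\in Z\setminus U$, then $V_i\subseteq\mathcal C$. Conditioning on $\mathcal C$ and the coins therefore bounds the two-arm probability by
$$\mathbb E\big[\mathbf 1_{\{x\leftrightarrow u\}}\,\tau^{Z\setminus U}(y,v)\big].$$
We split this expectation into three cases.

*Case 1: $\#U>N/4$.* Since $\mathbb P(x\leftrightarrow u,\ U=J)\le\tau^J(x,u)$, this case contributes at most

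$$\tau(y,v)\sum_{\#J>N/4}\tau^J(x,u).\tag{4.2}$$

*Case 2: $\#U\le N/4$ and $\#(Z\cap U)>cN/2$.* Fix $J$ with $\#J\le N/4$. The event $\{x\leftrightarrow u,\ U=J\}$ is preserved when coordinates inside the sets $V_i$, $i\in J$, are closed. The event $\{\#(Z\cap J)>cN/2\}$ is increasing, and depends only on those coordinates and their coins. Condition on everything else and apply the Harris inequality. It shows that the two events are negatively correlated. The second has probability at most
$$2^{-cN/2}(1+c)^{N/4}\le e^{-cN/32}.$$
Summing over $J$, this case contributes at most

$$e^{-cN/32}\,\tau(x,u)\,\tau(y,v).\tag{4.3}$$

*Case 3: $\#(Z\cap U)\le cN/2$.* Here $\tau^{Z\setminus U}(y,v)$ is at most
$$\psi(Z):=\max_{\#D\le cN/2}\tau^{Z\setminus D}(y,v).$$
The function $\psi$ is decreasing, so the Harris inequality bounds the contribution by $\tau(x,u)\,\mathbb E\psi(Z)$. Chernoff's bound gives $\mathbb P(\#Z<3cN/4)\le e^{-cN/32}$. Outside that event, every set $Z\setminus D$ in the maximum has at least $\#Z/3$ elements. This case therefore contributes at most

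$$\tau(x,u)\Big(e^{-cN/32}\tau(y,v)+\mathbb E\sum_{J'\subseteq Z,\ \#J'\ge\#Z/3}\tau^{J'}(y,v)\Big).\tag{4.4}$$

Let $w_N(J,J')$ be the coefficients in the sum of (4.2), (4.3) and (4.4), where $\tau=\tau^\emptyset$. The left side of (4.1) is then at most
$$2^N2^{-2N}+2e^{-cN/32}+\mathbb E\big[2^{\#Z}2^{-8\#Z/3}\big]\le2^{-N}+2e^{-cN/32}+(1-c/2)^N\le4e^{-cN/32}.\qquad∎$$

## 5. Barriers

Fix integers $R\ge0$, $\ell\ge10\delta$ and $h\ge2\ell$, and a set of pairs $\mathcal P\subseteq G\times G$. A path from $x$ to $y$ is *obstructed at $i$* if $(a,b)\in\mathcal P$ for all of its vertices $a,b$ such that
$$a\in B(z_{x,y}(ih),R),\qquad b\in B(z_{x,y}(ih+\ell),R).$$
In particular, a path that misses either ball is obstructed at $i$.

Let $J$ be a nonempty finite set of positive integers. When $d(x,y)\ge(1+\max J)h$, let $A_J(x,y)$ be the probability that some open path from $x$ to $y$ is obstructed at every $i\in J$. Put $A_J=0$ on other pairs, and put $A_\emptyset=T$.

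**Proposition 5.1.** *Given $p_0>0$ and $K\ge1$, there are $R$ and $\beta>0$ such that the following holds for all $\ell,h,\mathcal P$ as above and all $0\le\eta\le\epsilon/4$. If a $p_0$-process satisfies*

$$\|T^{(n)}\|_\Sigma\le Ke^{\eta n}\quad(n\ge0),\qquad\|T\mathbf 1_{\mathcal P}\|_\Sigma\le\beta,\tag{5.1}$$

*then $\|A_J^{(n)}\|_\Sigma\le K\,2^{-8\#J}e^{\eta n}$ for all $J$ and $n$.*

*Proof.* Put
$$\phi(r)=8p_0^{-1}K(2r+2\delta+1)^3e^{-\epsilon r/2},\qquad\Phi=\sum_{r\ge0}\phi(r).$$
Choose $R$ and $\beta$ so that

$$2\Phi\sum_{r>R}\phi(r)+\beta\Phi^2\le2^{-8}.\tag{5.2}$$

We may assume that $k=\#J\ge1$ and $n\ge(1+\max J)h$. List the times $ih$ and $ih+\ell$, for $i\in J$, as $t_1<\dots<t_{2k}$. Put $t_0=0$ and $t_{2k+1}=n$. All gaps are at least $10\delta$.

Let $d(x,y)=n$. For a tuple $(a_1,\dots,a_{2k})$, put $r_i=d(a_i,z_{x,y}(t_i))$. Call the tuple *admissible* if $(a_{2j-1},a_{2j})\in\mathcal P$ whenever $r_{2j-1},r_{2j}\le R$.

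An obstructed path stays obstructed after loop erasure, and every tuple of its vertices is admissible. Multiplying the $2k$ inequalities of Lemma 3.3, we see that the admissible tuples it visits in order have total weight at least $1$, where a tuple has weight $\prod_i8e^{-\epsilon r_i}$. Take expectations and apply (2.1), with $a_0=x$ and $a_{2k+1}=y$:
$$A_J(x,y)\le\sum_{\text{admissible}}\ \prod_{i=1}^{2k}8p_0^{-1}e^{-\epsilon r_i}\prod_{i=0}^{2k}\tau(a_i,a_{i+1}).$$

Now fix $r_1,\dots,r_{2k}$ and apply Lemma 3.5. By (5.1), the norm of the $i$-th factor is at most
$$b_i=K(2r_i+1)(2r_{i+1}+1)\,e^{\eta(t_{i+1}-t_i+r_i+r_{i+1})}.$$
If $i$ is odd and $r_i,r_{i+1}\le R$, we may use the kernel $T\mathbf 1_{\mathcal P}$ for this factor. Its norm is at most $\beta\le\beta b_i$.

Since $2\eta\le\epsilon/2$, the total factor attached to $r_i$ is at most $\phi(r_i)$. The sum over the radii splits into $k$ identical sums over pairs:
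$$\|A_J^{(n)}\|_\Sigma\le Ke^{\eta n}\Big(\sum_{\max(r,r')>R}\phi(r)\phi(r')+\beta\sum_{r,r'\le R}\phi(r)\phi(r')\Big)^k.$$
The conclusion follows from (5.2). ∎

**Corollary 5.2.** *Let $p>0$. If the numbers $\|T_p^{(n)}\|_\Sigma$ are finite and tend to $0$, then $p<p_{2\to2}$.*

*Proof.* Let $K\ge1$ bound these numbers, and take $R,\beta$ from Proposition 5.1. Put $\eta=0$, $h=2\ell$ and $\mathcal P=\{|d-\ell|\le2R\}$. Then (5.1) holds for large $\ell$. Every path is obstructed at every index, so
$$\|T_p^{(n)}\|_\Sigma\le K\,2^{-8(\lfloor n/h\rfloor-1)}.$$
By (3.2), $T_p$ is bounded. Apply Lemma 2.1. ∎

## 6. Crossing the threshold

The following criterion holds for any model.

**Proposition 6.1.** *Let $p_0>0$ and $K_0\geq1$. Suppose that $T_{p_0}$ is tight on $X$ and that $\|T_{p_0}^{(n)}\|_\Sigma\le K_0$ for all $n$. Then $p_0<p_u$. Moreover, there are $\lambda,s_0>0$ such that*

$$\big\|T_{p_0+s}^{(n)}-T_{p_0}^{(n)}\big\|_\Sigma\le K_0\big(e^{\lambda s(n+1)}-1\big)\qquad(0\le s\le s_0,\ n\ge0).\tag{6.1}$$

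*Proof.* By (3.2) and exponential growth, $p_0<1$. We choose constants in the following order.

1. Put $K=6K_0$, and take $R,\beta$ from Proposition 5.1.
2. Take $\ell$ from Lemma 3.4 for $r=R+\delta$.
3. By tightness, choose $m$ so that $\mathcal P=\{d\le\ell+2R,\ d_S>m\}$ satisfies $\|T_{p_0}\mathbf 1_{\mathcal P}\|\le\beta/4$.
4. Take an integer $\rho\ge1$ from Lemma 3.4 for this $m$, and put $h=2(\ell+r+\rho+2)$.
5. Let $c$ be the probability that $B_S(id,\rho)$ is full at parameter $p_0$, and put $\eta_0=\min\{\epsilon/4,\ c/(128h)\}$.

**Claim 6.2.** *There is $C_1$ such that every $p_0$-process satisfying (5.1) with some $0\le\eta\le\eta_0$ has $\|\Pi^{(n)}\|_\Sigma\le C_1(n+1)e^{\eta n}$ for all $n$.*

*Proof of Claim 6.2.* Fix $x,y,u,v$ with $d(x,y)=n$ and $d_S(u,v)\le2$. Put
$$j=(x|y)_u,\qquad N=N(j)=\max\{0,\lfloor j/h\rfloor-1\}.$$
For $1\le i\le N$, let $V_i$ be a $d_S$-ball of radius $\rho$ that is centered in $B(z_{u,x}(ih),r)$ and contains
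$$\mathrm{Gate}_{r,m}\big(z_{u,x}(ih),\,z_{u,x}(ih+\ell)\big).$$
By the choice of $h$, these balls are disjoint from each other and from $B_S(u,2)$.

A path from $u$ to $x$ that avoids $V_i$ is obstructed at $i$. Indeed, a pair $(a,b)$ violating the definition would have $d_S(a,b)\le m$, and then $a$ would lie in the gate. The same holds for paths from $u$ to $y$, because $z_{u,x}$ and $z_{u,y}$ are $\delta$-close up to time $j$. Opening a shortest path from $v$ to $u$ and using the Harris inequality, we obtain
$$\tau^J(x,u)\le A_J(u,x),\qquad\tau^{J'}(y,v)\le p_0^{-3}\tau^{J'}(y,u)\le p_0^{-3}A_{J'}(u,y).$$
Proposition 4.1 now gives, with $C=p_0^{-3}\#B_S(id,2)$,
$$\Pi(x,y)\le C\sum_u\sum_{J,J'}w_{N(j)}(J,J')\,A_J(u,x)\,A_{J'}(u,y).$$

Group the vertices $u$ by $n_1=d(u,x)$ and $n_2=d(u,y)$. Then $n_1+n_2=n+2j$, and each $j\in\frac12\mathbb Z_{\ge0}$ corresponds to at most $n+1$ pairs $(n_1,n_2)$. By Lemma 3.1, $u$ is within $\lceil j\rceil+2\delta$ of $z_{x,y}(\lfloor n_1-j\rfloor)$.

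Apply Lemma 3.5 with $k=1$ to the transpose of $A_J^{(n_1)}$ and to $A_{J'}^{(n_2)}$. Together with Proposition 5.1 and (4.1), this gives
$$\|\Pi^{(n)}\|_\Sigma\le C(n+1)\sum_j(2j+8\delta)\,K^2e^{\eta(n+2j)}\cdot4e^{-cN(j)/32}.$$
Since $N(j)\ge j/h-2$ and $2\eta\le c/(64h)$, the sum is at most a constant times $e^{\eta n}$, uniformly in $\eta$. This proves the claim. ∎

Fix a finite set $\Lambda$ of coordinates. By (2.3) and the claim, there is $C_2$, independent of $\Lambda$, such that

$$\|\partial_sT_{s,\Lambda}^{(n)}\|_\Sigma\le C_2(n+1)e^{\eta n}\tag{6.2}$$

whenever $T_{s,\Lambda}$ satisfies (5.1) with $0\le\eta\le\eta_0$. Put $\lambda=C_2/K_0$. Choose $0<s_0\le(1-p_0)/2$ with
$$\lambda s_0\le\eta_0,\qquad s_0\sum_{n\le\ell+2R}C_2(n+1)e^{\eta_0n}\le\beta/4.$$
We show that for all $s\le s_0$,

$$\|T_{s,\Lambda}^{(n)}-T_{p_0}^{(n)}\|_\Sigma\le K_0\big(e^{\lambda s(n+1)}-1\big)\quad(n\ge0),\qquad\|T_{s,\Lambda}\mathbf 1_{\mathcal P}\|_\Sigma\le\beta/2.\tag{6.3}$$

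This holds at $s=0$. Suppose that it holds on $[0,s_1]$. Define $\sigma>0$ by $(1+\sigma/p_0)^{\#\Lambda}=2$, and put $s_2=\min\{s_1+\sigma,s_0\}$. By (2.2), every $s\le s_2$ satisfies
$$\|T_{s,\Lambda}^{(n)}\|_\Sigma\le2K_0e^{\lambda s(n+1)}\le Ke^{\lambda sn},\qquad\|T_{s,\Lambda}\mathbf 1_{\mathcal P}\|_\Sigma\le\beta.$$
So (6.2) holds on $[0,s_2]$ with $\eta=\lambda s$. Integrating from $0$ gives
$$\|T_{s,\Lambda}^{(n)}-T_{p_0}^{(n)}\|_\Sigma\le\int_0^sC_2(n+1)e^{\lambda t(n+1)}\,dt=K_0\big(e^{\lambda s(n+1)}-1\big).$$
Integrating (6.2) and summing over $n\le\ell+2R$ gives the second bound in (6.3). Thus (6.3) holds on $[0,s_2]$, and after finitely many repetitions on $[0,s_0]$.

Neither $\lambda$ nor $s_0$ depends on $\Lambda$. Letting $\Lambda$ increase proves (6.1).

Finally, (3.2) and $B_S(id,n)\subseteq B(id,n)$ give
$$\big(\inf_g\tau_{p_0+s}(g)\big)^2\,\#B_S(id,n)\le(n+1)K_0^2\,e^{2\lambda s(n+1)}.$$
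For small $s>0$, the number $2\lambda s$ is below the exponential growth rate of $\Gamma$. The infimum then vanishes, so $p_0+s\le p_u$. ∎

## 7. Branching sets

It remains to bound $\|T_p^{(n)}\|_\Sigma$. In Lemma 7.1 and Proposition 7.2, the pair $(p,q)$ is either $(p_c,1)$ or $(p_{2\to2},2)$. In both cases $\sum_g\tau_{p'}(g)^q<\infty$ for all $p'<p$.

**Lemma 7.1** (cf. [Hut19, Lemma 5.5]). *Let $A\subseteq G$ and $f\in G$. Suppose that for every $k$ the map $(a_1,\dots,a_k)\mapsto a_1f\cdots a_kf$ is at most $M^k$-to-one on $A^k$. Then $\sum_{a\in A}\tau_p(a)^q\le M\tau_p(f)^{-q}$.*

*Proof.* For $p'<p$, the Harris inequality gives
$$\Big(\tau_{p'}(f)^q\sum_{a\in A}\tau_{p'}(a)^q\Big)^k\le M^k\sum_g\tau_{p'}(g)^q<\infty.$$
Take $k$-th roots, let $k\to\infty$, and then let $p'\uparrow p$. ∎

Write $\mu(A)=\sum_{a\in A}\tau_p(a)^q$.

**Proposition 7.2.** *For every model:*

1. *$\sup_n\mu(\Sigma_n)<\infty$;*
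2. *$\sup_{y\in G}\mu\{g\in\Sigma_n:(g|y)_{id}\ge n/2\}\to0$ as $n\to\infty$.*

*Proof.* Take four independent loxodromic elements. Choose $K$ so that powers of different ones have Gromov product at most $K-\delta$ at $id$. Put $r=2K+6\delta$. Let $F$ consist of one power of each element, of length greater than $\max\{r,L(3r)\}$.

By (H1), for each $y$ at most one $f\in F$ has $(y|f)_{id}>K$, and at most one has $(y|f^{-1})_{id}>K$. For $|a|>r$, call $f\in F$ *suitable* for $a$ if
$$(a^{-1}|f)_{id}\le K,\qquad(a|f^{-1})_{id}\le K.$$
At least two elements of $F$ are suitable for $a$.

**Observation 7.3.** *Suppose that $g=a_1f\cdots a_kf=b_1f\cdots b_kf$, where $f$ is suitable for all $a_i$ and $b_i$. If $|a_1|=|b_1|$, then $a_1^{-1}b_1$ lies in a set of at most $M(3r)$ elements that depends only on $f$.*

To see this, apply Lemma 3.2 to the sequence $id,\,a_1,\,a_1f,\,a_1fa_2,\dots,g$. Each of its points $w$ satisfies $(id|g)_w\le K+2\delta$. By Lemma 3.1, $w$ is within $r$ of $z_{id,g}(\min\{|w|,|g|\})$. The same holds for the sequence built from the $b_i$. The lengths $|a_1f|$ and $|b_1f|$ differ by at most $2K$. Hence $d(a_1,b_1)\le2r$ and $d(a_1f,b_1f)\le3r$, and (3.1) proves the observation.

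(1) Let $n>r$, and let $A$ be the set of elements of $\Sigma_n$ for which a given $f$ is suitable. Applying the observation and cancelling one factor at a time verifies the hypothesis of Lemma 7.1 with $M=M(3r)$. Four such sets cover $\Sigma_n$, so $\mu(\Sigma_n)$ is bounded for $n>r$. For $n\le r$, use $\tau_p(a)\le\tau_p(ag_0)/\tau_p(g_0)$ with a fixed $g_0$ of length greater than $2r$.

(2) Suppose not. Then there are $c>0$, integers $n_i\to\infty$, points $y_i$ and finite sets $A_i\subseteq\Sigma_{n_i}$ such that $\mu(A_i)\ge c$ and $(a|y_i)_{id}\ge n_i/2$ for $a\in A_i$. Pass to a subsequence with $n_1>10(K+\delta)$ and $n_{i+1}\ge4n_i$. By a diagonal argument, we may also assume that for each $a\in A_i$ and $f\in F$ the inequality

$$(a^{-1}y_j|f)_{id}\le K\tag{7.1}$$

holds either for all $j>i$ or for no $j>i$.

For each $a$, inequality (7.1) excludes at most one $f$, so some suitable $f$ satisfies it. Consequently there are $f\in F$ and $A\subseteq\bigcup_iA_i$ with $\mu(A)=\infty$ such that $f$ is suitable and satisfies (7.1) for every $a\in A$.

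Suppose that $g=a_1f\cdots a_kf=b_1f\cdots b_kf$ with all letters in $A$, and that $a_1\in A_i$ and $b_1\in A_j$ with $i<j$. Lemma 3.2 gives $(b_1|g)_{id}\ge n_j-K-2\delta$. By (H1), $(g|y_j)_{id}\ge n_j/2-\delta$, and so
$$(g|y_j)_{a_1}\ge n_j/2-\delta-n_i>K+\delta.$$
Lemma 3.2, applied to the sequence starting at $a_1$, also gives
$$(a_1f|g)_{a_1}\ge|f|-K-2\delta>K+\delta.$$
Now (H1) yields $(a_1f|y_j)_{a_1}>K$, contrary to (7.1).

Thus $|a_1|=|b_1|$ in any such pair of factorizations. Observation 7.3 and Lemma 7.1 then give $\mu(A)<\infty$, a contradiction. ∎

**Proposition 7.4.** *Let $p=p_{2\to2}$. Suppose that $X$ is locally finite, or that $X$ is a quasi-tree on which $T_p$ is tight. Then $\sup_n\|T_p^{(n)}\|_\Sigma<\infty$.*

*Proof.* The locally finite case follows from Lemma 3.6 and Proposition 7.2(1).

Let $X$ be a quasi-tree. Tightness implies that $T_p\mathbf 1_{\{d\le D\}}$ is bounded for every $D$. Take $\Delta$ from Lemma 3.3, and take $\ell$ from Lemma 3.4 for $r=\Delta+\delta$. Put $\kappa=p^{-1}(2\Delta+2\delta+1)$, and choose $m$ with

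$$\big\|T_p\mathbf 1_{\{d\le\ell+2\Delta,\ d_S>m\}}\big\|\le\frac1{2\kappa}.\tag{7.2}$$

Let $\rho$ be the corresponding constant from Lemma 3.4.

We may assume $n\ge2\ell$. Fix one block of $T_p^{(n)}$. The number $t_*=(id|y)_x$ is the same for all pairs $(x,y)$ in its support. Put $N=\lfloor n/\ell\rfloor-1$, $t_i=i\ell$ for $0\le i\le N$, and $t_{N+1}=n$. Choose $i_*$ with $t_{i_*}\le t_*\le t_{i_*+1}$.

By Lemma 3.3, an open simple path from $x$ to $y$ visits vertices $a_i\in B(z_{x,y}(t_i),\Delta)$ in order, where $a_0=x$ and $a_{N+1}=y$. Call step $i$ *short* if $1\le i<N$ and $d_S(a_i,a_{i+1})\le m$. Define two indices.

- Let $i_+$ be the least $i>i_*$ such that step $i$ is short, or $N+1$ if there is none.
- Let $i_-$ be the greatest $i\le i_*$ such that step $i-1$ is short, or $0$ if there is none.

Fix the values of $i_-$ and $i_+$. Cut the path at $a_{i_-},\dots,a_{i_+}$ and apply (2.1). The steps $i_-\le i<i_+$ contribute the kernel in (7.2), except possibly for $i\in\{0,i_*,N\}$. These exceptions contribute the bounded kernel $T_p\mathbf 1_{\{d\le2\ell+2\Delta\}}$.

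If $i_+\le N$, there is a final piece from $a=a_{i_+}$ to $y$. We have $n-t_{i_+}\le(x|id)_y$, and step $i_+$ is short. So (H2) places $a$ in
$$\mathrm{Gate}_{r,m}\big(z_{y,id}(n-t_{i_+}),\ z_{y,id}(n-t_{i_+}-\ell)\big),$$
a set that does not depend on $x$. The final piece contributes the kernel $\tau_p(a,y)$, restricted to such $a$ and to $|d(a,y)-(n-t_{i_+})|\le\Delta$.

Each column of this kernel has at most $\#B_S(id,\rho)$ nonzero entries. Its rows have uniformly bounded $\ell^2$ norm by Proposition 7.2(1). The Cauchy–Schwarz inequality then bounds its operator norm by a constant. The initial piece from $x$ to $a_{i_-}$ is handled symmetrically.

Each cut point costs a factor $\kappa$ in (2.1) and Lemma 3.5 together. So the pair $(i_-,i_+)$ contributes at most $C2^{-(i_+-i_-)}$ to the norm of the block. The sum over $i_-\le i_*<i_+$ is bounded independently of $n$ and of the block. ∎

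**Proof of Theorem 1.** Fix any model and a block of $T_{p_c}^{(n)}$. Its row and column sums are uniformly bounded by Proposition 7.2(1).

The numbers $(id|y)_x$ and $(id|x)_y$ are constant on the support of the block, and their sum is $n$. If the first is at least $n/2$, then $(x^{-1}y|x^{-1})_{id}\ge n/2$, and Proposition 7.2(2) bounds all row sums by a quantity that tends to $0$ with $n$. Otherwise the same holds for the column sums. The Schur test gives $\|T_{p_c}^{(n)}\|_\Sigma\to0$. By Corollary 5.2, $p_c<p_{2\to2}$.

The inequality $p_{2\to2}\le p_u$ was noted in Subsection 2.1. Under the tightness hypothesis, Proposition 7.4 lets us apply Proposition 6.1 at $p_0=p_{2\to2}$. Hence $p_{2\to2}<p_u$. ∎

**Proof of Theorem 2.** Take $X=\Gamma$ and $p_0=p_{2\to2}$. If $\sum_g\tau_{p_0}(g)^2$ were finite, Lemma 3.6 and Corollary 5.2 would give $p_0<p_0$. So the sum diverges for all $p\ge p_0$. It remains to prove $p_0<p_{\exp}$.

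By Propositions 7.4 and 6.1, all small $s\ge0$ satisfy
$$\|T_{p_0+s}^{(n)}\|_\Sigma\le3K_0e^{\lambda sn}\qquad(n\ge0).$$
Moreover, (6.1) gives $\tau_{p_0+s}(g)\to\tau_{p_0}(g)$ as $s\downarrow0$, for each $g$. Take $R,\beta$ from Proposition 5.1 for $K=3K_0$.

Proposition 7.2(2), with $y=g$, shows that $\tau_{p_0}(g)\to0$ as $|g|\to\infty$. We can therefore choose first $\ell>\max\{2R,10\delta\}$, and then a small $s>0$, such that
$$\#B(id,R)\max_{||w|-\ell|\le2R}\tau_{p_0+s}(w)\le\beta,\qquad\lambda s\le\min\Big\{\frac\epsilon4,\frac1{2\ell}\Big\}.$$

Put $h=2\ell$. Given $g$ with $n=|g|\ge2h$, let $J=\{1,\dots,\lfloor n/h\rfloor-1\}$ and
$$\mathcal P=\bigcup_{i\in J}B(z_{id,g}(ih),R)\times B(z_{id,g}(ih+\ell),R).$$
The kernel $T_{p_0+s}\mathbf 1_{\mathcal P}$ is a direct sum of matrices of norm at most $\beta$, so (5.1) holds with $\eta=\lambda s$. Every path from $id$ to $g$ is obstructed at every $i\in J$. Proposition 5.1 gives
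$$\tau_{p_0+s}(g)=A_J(id,g)\le3K_0\,2^{-8(n/h-2)}e^{n/h}.$$
This decays exponentially in $n$. Hence $p_{\exp}\ge p_0+s$. ∎

## 8. Adding powers of a loxodromic element

Fix a quasi-tree model $X$ for $(G,S)$. By ping-pong, there are loxodromic elements $f,w$ that freely generate a free group. Let $E$ be the maximal virtually cyclic subgroup containing $f$. We use two standard facts ([BF02, Proposition 6], [DGO17, Section 6.1]).

- The subgroup $\langle f\rangle$ has finite index in $E$. In particular $\sum_{h\in E}e^{-|h|}<\infty$.
- For every $r$, the sets $\{a\in Y:d(a,Y')\le r\}$ have uniformly bounded diameter as $Y\ne Y'$ range over the left cosets of $E$.

The next lemma is a version of D. Osin's estimate for isolated components [Osi06, DGO17]. It has a short proof in a quasi-tree.

**Lemma 8.1.** *There is $C$ with the following property. Let $n\ge1$, and suppose that $h_0s_1h_1\cdots s_nh_n\in S$, where $h_i\in E$ and $s_i\in S$. If the cosets $Y_0=E$ and $Y_i=h_0s_1\cdots h_{i-1}s_iE$, $1\le i\le n$, are distinct, then $\sum_i|h_i|\le Cn$.*

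*Proof.* The partial products form a closed polygon with $2n+2$ corners. Map the corners to a simplicial tree by a fixed quasi-isometry $\varphi$, and join consecutive images by geodesics. This gives a closed walk with $2n+2$ sides.

Half of the sides have bounded length. The side corresponding to $h_i$ stays in a bounded neighborhood of $\varphi(Y_i)$, because $Y_i$ is coarsely connected. By the second fact above, any two sides share at most a constant number $C'$ of edges.

Cancelling backtracks one at a time pairs up the steps of the walk without crossings. Paired steps traverse the same edge, so they lie on different sides. Join two sides when they contain paired steps. The resulting simple graph is outerplanar, so it has at most $2(2n+2)$ edges. Each edge accounts for at most $C'$ pairs. The walk therefore has length at most $4C'(2n+2)$, and the lemma follows since $\varphi$ is a quasi-isometry. ∎

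**Proof of Theorem 3.** The elements $f^iw$, $1\le i\le k$, freely generate a semigroup. Apply Lemma 7.1 in $\Gamma_k$ at $p=p_{2\to2}(\Gamma_k)$, with $M=1$. We have $\tau_p(f^i)\ge p^2$ and $\tau_p(w)\ge p^{d_S(id,w)+1}$. Hence
$$k\,p^{\,2d_S(id,w)+6}\le1,$$
which is the required bound on $p_{2\to2}(\Gamma_k)$.

Now fix $s\in S\setminus E$. Edges labelled by powers of $f$ stay within cosets of $E$. Suppose that an open path in $\Gamma_k$ joins $E$ to $sE$. Erasing loops at the level of cosets gives distinct cosets $E=Y_0,\dots,Y_n=sE$, and $S$-edges of the path joining $Y_{i-1}$ to $Y_i$.

Such a sequence of edges is encoded by an identity $h_0s_1h_1\cdots s_nh_n=s$ as in Lemma 8.1. The number of possible sequences is therefore at most
$$(\#S)^n\,e^{Cn}\Big(\sum_{h\in E}e^{-|h|}\Big)^{n+1}\le C_3^n,$$
where $C_3\ge1$ does not depend on $k$. The $n$ edges are distinct and have distinct terminal vertices. So in both the bond and the site case, they are all open with probability at most $p^n$. For $p\le1/(3C_3)$ we obtain
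$$\mathbb P_p(E\leftrightarrow sE)\le\sum_{n\ge1}3^{-n}=\tfrac12.$$

Suppose that the infinite cluster were unique at such a $p$. The event that it meets a coset $gE$ has positive probability and is invariant under the infinite group $gEg^{-1}$. Since the product measure is mixing, this event has probability one. The cluster would then almost surely join $E$ to $sE$, a contradiction. Hence $p_u(\Gamma_k)\ge1/(3C_3)$ for every $k$. ∎
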